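# The Ising–Sherrington–Kirkpatrick model at all temperatures: Parisi formula, critical line and replica symmetry breaking

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spins on $\mathbb Z^d$ coupled both by a lattice interaction and by Sherrington–Kirkpatrick (SK) couplings of strength $\beta$. The pressure was previously computed only at high temperature. We prove a Parisi formula, with a unique minimizer, for every summable lattice interaction, at all temperatures and fields. For the nearest-neighbour ferromagnet we find the exact boundary of the paramagnetic phase: it is $\beta^2\sum_z\langle\sigma_0\sigma_z\rangle^2=1$, with correlations taken in the pure Ising model. When the Ising model is subcritical, replica symmetry is fully broken just beyond this line, and a lattice de Almeida–Thouless condition is exact near it. In dimension two, an arbitrarily weak SK term destroys ferromagnetism and replaces it by replica symmetry breaking. In dimensions three and higher, a replica-symmetric ferromagnet survives.

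## 1. Introduction and results

### 1.1 The model and previous work

Let $K:\mathbb Z^d\to\mathbb R$ be even, with $K(0)=0$ and $\|K\|=\sum_z|K(z)|<\infty$. Let $h\in\mathbb R$ and $\beta>0$. For a cube $\Lambda\subset\mathbb Z^d$ with $n$ sites and $\sigma\in\{\pm1\}^\Lambda$, put

$$U_\Lambda(\sigma)=\frac12\sum_{i,j\in\Lambda}K(i-j)\sigma_i\sigma_j+h\sum_{i\in\Lambda}\sigma_i,$$

$$p_\Lambda=\frac1n\mathbb E\log\sum_\sigma\exp\Big(U_\Lambda(\sigma)+\frac{\beta}{\sqrt{2n}}\sum_{i,j\in\Lambda}J_{ij}\sigma_i\sigma_j\Big).$$

Here $J_{ij}$, and $g_i$ below, are independent standard Gaussians. Limits in $\Lambda$ are taken as the side length tends to infinity.

Let $\mathrm{RFIM}_q$ be the random field Ising model with interaction $K$ and fields $h+\beta\sqrt q\,g_i$. Write $p^{\rm RFIM}(q)$ for its pressure.

Comets, Giacomin and Lebowitz [CGL] showed, for ferromagnetic $K$ at $h=0$ and high temperature, that $p=\lim p_\Lambda$ equals the annealed value $p^{\rm Ising}+\beta^2/4$. Comets, Guerra and Toninelli [CGT] proved that $p$ exists for exponentially decaying $K$. When $K$ and $\beta$ are small enough, they obtained

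$$p=\min_{0\le q\le1}\Big\{p^{\rm RFIM}(q)+\frac{\beta^2}4(1-q)^2\Big\}.\tag{RS}$$

They left open the true critical line and the low-temperature regime. In particular, they asked whether replica symmetry breaking is robust to interactions that are not of mean-field type. To my knowledge these are the best previous results for the model.

Much more is known when $K=0$:

- the Parisi formula [Gu, Ta] and uniqueness of its minimizer [AC1];
- necessity [To] and sufficiency [L1] of the de Almeida–Thouless condition;
- full replica symmetry breaking at $h=0$, first near $\beta=1$ [Zh] and then for all $\beta>1$ [L2].

Parisi formulas are also known with an added Curie–Weiss term [Che] and for vector spins with a product reference measure [Pa, CM]. All these models are purely mean-field.

### 1.2 General interactions

Let $f_\Lambda(x)=\log\sum_\sigma e^{U_\Lambda(\sigma)+x\cdot\sigma}$ for $x\in\mathbb R^\Lambda$, and let $\langle\cdot\rangle_x$ be the corresponding Gibbs average. For a probability measure $\zeta$ on $[0,1]$, write $\zeta_s=\zeta([0,s])$. Let $\Phi=\Phi_{\Lambda,\zeta}$ solve

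$$\partial_s\Phi+\frac{\beta^2}2\big(\Delta\Phi+\zeta_s|\nabla\Phi|^2\big)=0\quad\text{on }[0,1]\times\mathbb R^\Lambda,\qquad \Phi(1,\cdot)=f_\Lambda,\tag{1.1}$$

and set

$$P_\Lambda(\zeta)=\frac1n\Phi_{\Lambda,\zeta}(0,0)-\frac{\beta^2}2\int_0^1s\,\zeta_s\,ds .$$

**Theorem 1 (Parisi formula).** For all $d,K,h,\beta$, the functionals $P_\Lambda$ converge uniformly to a weakly continuous, strictly convex functional $P$, and

$$p=\min_\zeta P(\zeta).$$

The unique minimizer $\zeta^*$ depends continuously on $(\beta,h)$. The pressure is $C^1$ in $\beta$, and the overlap $R=\sigma^1\cdot\sigma^2/n$ of two replicas satisfies $\mathbb E\langle R^2\rangle\to\int q^2\,d\zeta^*(q)$.

The expression in braces in (RS) is $P(\delta_q)$. As usual, we call the model *replica symmetric* if $\zeta^*$ is a point mass, which is equivalent to (RS). Otherwise *replica symmetry is broken*, and $p$ is strictly below the right side of (RS).

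When $\mathrm{RFIM}_q$ almost surely has a unique Gibbs state $\langle\cdot\rangle_\infty$, consider the conditions

$$q=\mathbb E\langle\sigma_0\rangle_\infty^2,\qquad \beta^2\sum_{z\in\mathbb Z^d}\mathbb E\langle\sigma_0;\sigma_z\rangle_\infty^2\le1.\tag{AT}$$

The semicolon denotes covariance.

**Theorem 2.** Let $K$ and $h$ be arbitrary.

(a) If $\zeta^*=\delta_q$ and $\mathrm{RFIM}_q$ almost surely has a unique Gibbs state, then (AT) holds. If moreover $h=0$, then $q=0$.

(b) Replica symmetry is broken for all sufficiently large $\beta$.

### 1.3 The ferromagnet

In Theorems 3–5, $K(z)=\kappa\mathbf 1_{\{|z|_1=1\}}$ with $\kappa\ge0$. Let $\kappa_c$ be the Ising critical point, with $\kappa_c=\infty$ if $d=1$. Let $G(z)$ be the two-point function of the infinite-volume Ising model with zero field and free boundary conditions. Define

$$B=\sum_zG(z)^2\in[1,\infty],\qquad \beta_c(\kappa)=B^{-1/2}.$$

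**Theorem 3 (critical line).**

(a) If $\beta\le\beta_c(\kappa)$, then (RS) holds for every $h$.

(b) At $h=0$, one has $p=p^{\rm Ising}+\beta^2/4$, that is $\zeta^*=\delta_0$, if and only if $\beta\le\beta_c(\kappa)$.

(c) Suppose $\kappa\le\kappa_c$ or $d\le2$. At $h=0$, replica symmetry is broken for every $\beta>\beta_c(\kappa)$.

For $d=1$ the line is $\beta^2\cosh2\kappa=1$. For $d\ge2$, we have $B=\infty$ when $\kappa>\kappa_c$. At $\kappa=\kappa_c$, we have $B=\infty$ exactly when $d\le4$ (see [DP]). So at the Ising critical point, every $\beta>0$ breaks replica symmetry in dimensions $2,3,4$, whereas a positive threshold must be crossed when $d\ge5$.

**Theorem 4 (the transition).** For each $\kappa<\kappa_c$ there is $\varepsilon>0$ with the following properties.

(a) If $h=0$ and $\beta_c<\beta<\beta_c+\varepsilon$, then $\operatorname{supp}\zeta^*=[0,q_*]$ for some $q_*>0$. On each interval $[s_0,q_*]$ with $s_0>0$, the measure $\zeta^*$ dominates a positive multiple of Lebesgue measure.

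(b) If $|\beta-\beta_c|<\varepsilon$ and $|h|<\varepsilon$, then $\zeta^*=\delta_q$ if and only if $q$ satisfies (AT).

Let $m_*=\lim_{h\downarrow0}(p(h)-p(0))/h$ be the spontaneous magnetization.

**Theorem 5 (role of the dimension).** Let $\beta>0$.

(a) If $d\le2$, then $m_*=0$ for every $\kappa$.

(b) If $d\ge3$ and $\kappa\ge\kappa_1(\beta,d)$, then $m_*\ge1/2$ and (RS) holds for every $h$.

By Theorems 3(c) and 5(a), an arbitrarily weak SK term turns the whole ferromagnetic phase of the planar Ising model into an unmagnetized phase with broken replica symmetry. A weak random field also destroys the magnetization [AW], but it does not break replica symmetry [Cha].

We do not identify the law of the overlap beyond its second moment. Nor do we locate the boundary of the replica-symmetric ferromagnet for $d\ge3$.

**Method.** The variational formula follows by cutting the lattice into blocks and applying the vector-spin theory. The main work is to analyse it. Equation (1.1) lives in a space of diverging dimension, and its terminal condition may have a phase transition of its own. We use three estimates that are uniform in the volume: a strict convexity bound (Lemma 7), an entropy comparison with the RFIM (Lemma 8), and a Poincaré inequality that excludes gaps in the support (Section 6).

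Throughout, $c$ and $L$ denote positive constants independent of $\Lambda$ and $\zeta$, and locally uniform in $(\beta,h)$. For a matrix or tensor, $\|\cdot\|^2$ is the sum of the squared entries.

## 2. The Parisi equation in finite volume

### 2.1 Basic identities

This subsection holds with any function $U$ on $\{\pm1\}^\Lambda$ in place of $U_\Lambda$. It is the $n$-dimensional form of the calculus in [AC1, AC2, JT].

First let $\zeta$ have finite support. If $\zeta_\cdot=m$ on $[s,t)$, then

$$\Phi(s,x)=m^{-1}\log\mathbb E\,e^{m\Phi(t,x+\beta\sqrt{t-s}\,g)},$$

read as an expectation when $m=0$. Let $W$ be a Brownian motion in $\mathbb R^\Lambda$, and define

$$dX_s=\beta^2\zeta_su_s\,ds+\beta\,dW_s,\qquad u_s=\nabla\Phi(s,X_s),\qquad C_s=D^2\Phi(s,X_s).$$

We take $X_0=0$ unless another starting point is specified. Itô's formula gives

$$du_s=\beta C_s\,dW_s,\qquad dC_s=-\beta^2\zeta_sC_s^2\,ds+d(\text{martingale}).\tag{2.1}$$

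Given $W$, sample $\sigma$ from $\langle\cdot\rangle_{X_1}$. Let $\mathbb E_s$ denote conditional expectation given $W$ up to time $s$, and let $\nu_s$ be the corresponding conditional law of $\sigma$. Then $u_s=\nu_s(\sigma)\in(-1,1)^\Lambda$, and

$$C_s=\mathbb E_s\Big[C_t+\beta^2\int_s^t\zeta_rC_r^2\,dr\Big]\quad(s\le t),\qquad \operatorname{Cov}_{\nu_s}=\mathbb E_s\Big[C_1+\beta^2\int_s^1C_r^2\,dr\Big].\tag{2.2}$$

Hence, in the positive semidefinite order,

$$\mathbb E_sC_1\preceq C_s,\qquad \zeta_s\operatorname{Cov}_{\nu_s}\preceq C_s\preceq\operatorname{Cov}_{\nu_s}.\tag{2.3}$$

Subtracting the equations for $\zeta$ and $\zeta'$ gives

$$\Phi_{\zeta'}(s,x)-\Phi_\zeta(s,x)=\frac{\beta^2}2\int_s^1(\zeta'_t-\zeta_t)\,\mathbb E|\nabla\Phi_{\zeta'}(t,\bar X_t)|^2\,dt,\tag{2.4}$$

where $\bar X_s=x$, and $\bar X$ has noise $\beta\,dW$ and drift $\frac{\beta^2}2\zeta_t(\nabla\Phi_\zeta+\nabla\Phi_{\zeta'})$. In particular $P_\Lambda$ is $\beta^2$-Lipschitz for the distance $\int|\zeta_t-\zeta'_t|\,dt$, which metrizes weak convergence.

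For fixed $\Lambda$, all spatial derivatives of positive order are bounded uniformly in $\zeta$. For orders one and two, apply the preceding identities from an arbitrary starting point. Higher derivatives solve linear equations whose coefficients are bounded by induction. By (2.4) and interpolation, $\Phi$ and its spatial derivatives therefore extend continuously to all $\zeta$. This defines the solution of (1.1) in general, and all the identities persist.

Since $\Delta f+|\nabla f|^2=n$, the solution for $\delta_0$ is $f+n\beta^2(1-s)/2$. Thus (2.4) yields

$$0\le f(x)+\frac{n\beta^2}2(1-s)-\Phi(s,x)\le\frac{n\beta^2}2\int_s^1(1-\zeta_t)\,dt.\tag{2.5}$$

This also gives the value of $P(\delta_q)$ stated after Theorem 1.

Itô's formula and completion of the square give the representation of [AC1]:

$$\Phi(s,x)=\max_v\mathbb E\Big[f\Big(x+\beta^2\!\int_s^1\!\zeta_tv_t\,dt+\beta(W_1-W_s)\Big)-\frac{\beta^2}2\int_s^1\!\zeta_t|v_t|^2dt\Big].\tag{2.6}$$

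The maximum is over progressive $[-1,1]^\Lambda$-valued controls and is attained at $v=u$. Consequently $\Phi$ is convex in $\zeta$ and in $x$, and it is $1$-Lipschitz in $f$ for the supremum norm.

Define $\Gamma(s)=\Gamma_\zeta(s)=\frac1n\mathbb E|u_s|^2$ and $H(q)=\int_q^1(\Gamma(s)-s)\,ds$. By (2.1),

$$\Gamma'(s)=\frac{\beta^2}n\mathbb E\|C_s\|^2.\tag{2.7}$$

By (2.4), the derivative of $P_\Lambda$ at $\zeta$ toward $\zeta'$ is $\frac{\beta^2}2\int H\,d(\zeta'-\zeta)$. Convexity gives

$$P_\Lambda(\zeta')-P_\Lambda(\zeta)\ge\frac{\beta^2}2\int H\,d(\zeta'-\zeta).\tag{2.8}$$

So $\zeta$ minimizes $P_\Lambda$ if and only if it is supported on minimizers of $H$. In that case

$$\Gamma(q)=q,\qquad\Gamma'(q)\le1\qquad\text{for all }q\in\operatorname{supp}\zeta.\tag{2.9}$$

At interior points these are the first- and second-order conditions. The point $1$ is not a minimizer, because $\Gamma(1)<1$. If $0$ is a minimizer, then $H'(0)=-\Gamma(0)\ge0$, which forces $\Gamma(0)=0$ and then $H''(0)\ge0$.

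### 2.2 Strict convexity, uniformly in the volume

We return to $U=U_\Lambda$ and put $A=|h|+\|K\|$. Conditioning on the other spins, and bounding the drift of $X$, we get

$$\tanh(x_i-A)\le\langle\sigma_i\rangle_x\le\tanh(x_i+A),\qquad |X_{s,i}-\beta W_{s,i}|\le\beta^2\int_0^s\zeta_t\,dt.\tag{2.10}$$

Together with (2.3), this gives

$$\mathbb E_s\cosh^{-2}\big(\beta|W_{1,i}|+\beta^2+A\big)\le C_{s,ii}\le1-u_{s,i}^2,\qquad\text{so}\quad\mathbb EC_{s,ii}\ge c.\tag{2.11}$$

**Lemma 6.** For all $x,y\in\mathbb R^\Lambda$,
$$y\cdot D^2f(x)y\ge c\sum_ie^{-4|x_i|}y_i^2.$$

*Proof.* Work under $\langle\cdot\rangle_x$. Let $t_i$ be the conditional mean of $\sigma_i$ given the other spins, and let $\eta_i=\sigma_i-t_i$. Then $\langle\eta_i\rangle=0$ and $\langle\eta_i\sigma_j\rangle=\delta_{ij}v_i$, where

$$v_i=\langle\eta_i^2\rangle=\langle1-t_i^2\rangle\in\big[e^{-2|x_i|-2A},1\big].$$

For $j\ne i$, write $t_j=\alpha+\gamma\sigma_i$, where $\alpha,\gamma$ do not depend on $\sigma_i$ and $|\gamma|\le|K(i-j)|$. Then

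$$|\langle\eta_i\eta_j\rangle|=|\langle\eta_it_j\rangle|=|\langle\gamma(1-t_i^2)\rangle|\le|K(i-j)|.$$

Thus $\langle(w\cdot\eta)^2\rangle\le(1+\|K\|)|w|^2$ for every $w$. Take $w_i=v_iy_i$. By Cauchy–Schwarz,

$$|w|^4=\langle y\cdot\sigma\,;w\cdot\eta\rangle^2\le\big(y\cdot D^2f(x)y\big)(1+\|K\|)|w|^2.\qquad\square$$

**Lemma 7.** Let $\zeta=(\zeta^0+\zeta^1)/2$ and $w(s)=\int_s^1(\zeta^1_t-\zeta^0_t)\,dt$. Then

$$\tfrac12P_\Lambda(\zeta^0)+\tfrac12P_\Lambda(\zeta^1)-P_\Lambda(\zeta)\ge c\Big(\int_0^1w(s)^2ds\Big)^2.$$

*Proof.* Let $u$ be the optimal control for $\zeta$, and set

$$Z=\frac{\beta^2}2\int_0^1(\zeta^1_s-\zeta^0_s)u_s\,ds=\frac{\beta^2}2\Big(w(0)u_0+\int_0^1w(s)\,du_s\Big).$$

The first expression gives $|Z_i|\le\beta^2/2$. The second, with (2.1) and (2.11), gives $\mathbb EZ_i^2\ge c\int w^2$.

Use $u$ as a control for both $\zeta^0$ and $\zeta^1$ in (2.6). By Lemma 6 and (2.10), the left side of the claim is at least

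$$\frac1{2n}\mathbb E\big[f(X_1+Z)+f(X_1-Z)-2f(X_1)\big]\ge\frac cn\sum_i\mathbb E\big[Z_i^2e^{-4\beta|W_{1,i}|}\big].$$

Finally,
$$(\mathbb EZ_i^2)^2\le\mathbb E\big[Z_i^2e^{-4\beta|W_{1,i}|}\big]\,\mathbb E\big[Z_i^2e^{4\beta|W_{1,i}|}\big],$$
and the last factor is at most $L$. $\square$

We write $\zeta^\Lambda$ for the unique minimizer of $P_\Lambda$.

## 3. Proof of Theorem 1

**The vector-spin input.** We use Theorems 1.1 and 1.2 of Chen and Mourrat [CM], with $t=1/2$ and zero enrichment. They build on [Pa].

Let $\mu$ be a compactly supported probability measure on $\mathbb R^D$. Let $H_N$ be a centered Gaussian field on $\mathbb R^{D\times N}$ with covariance $N\xi(\sigma\tau^{\mathsf T}/N)$, where $\xi$ is a convex polynomial with $\xi(0)=0$. Then

$$-\lim_N\frac1N\mathbb E\log\int e^{H_N(\sigma)-\frac N2\xi(\sigma\sigma^{\mathsf T}/N)}d\mu^{\otimes N}=\sup_\pi\Big\{\psi(\pi)-\frac12\int_0^1\xi^*(2\pi)\Big\}.\tag{3.1}$$

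Here $\pi$ ranges over bounded increasing paths of positive semidefinite matrices, and $\xi^*(a)=\sup_{b\succeq0}(a\cdot b-\xi(b))$. For step paths,

$$\psi(\pi)=-\mathbb E\log\sum_\alpha v_\alpha\int e^{z_\alpha\cdot\tau-\tau\cdot\pi(1)\tau}\,d\mu(\tau).$$

The weights $v_\alpha$ form a Ruelle cascade, and $z_\alpha$ is a centered Gaussian field with covariance $2\pi(\alpha\wedge\alpha')$. The function $\psi$ extends by $L^1$ continuity. By the critical point representation [CM, Theorem 1.2], the supremum is attained at a path $\pi=\frac12\nabla\xi(\varpi)$, with $\varpi$ in the same class.

**Independent blocks.** Fix a cube $\Lambda'$ with $D$ sites. Take $N$ copies of it, with no lattice interaction between copies and with the SK interaction among all $ND$ spins. This is the above model with $\mu\propto e^{U_{\Lambda'}}$ and $\xi(a)=\beta^2(\operatorname{tr}a)^2/(2D)$.

Since $\nabla\xi$ is a multiple of the identity, we may restrict (3.1) to paths $\pi=\frac{\beta^2}2rI$ with $r\ge0$ scalar. For these paths,
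$$\frac12\int\xi^*(2\pi)=\frac{D\beta^2}4\int r^2.$$

Gaussian interpolation shows that $\psi$ is $\frac{D\beta^2}2$-Lipschitz in $r\in L^1$. Since $r^2-1\ge2(r-1)$, replacing $r$ by $r\wedge1$ does not decrease the functional. If $r\le1$ is the quantile function of $\zeta$, the usual recursion for cascades gives

$$\psi(\pi)=f_{\Lambda'}(0)+\frac{D\beta^2}2-\Phi_{\Lambda',\zeta}(0,0).$$

Also $\int s\,\zeta_s\,ds=\frac12(1-\int r^2)$, and $\frac N2\xi(\sigma\sigma^{\mathsf T}/N)=ND\beta^2/4$. Substituting into (3.1), the limiting pressure per spin of the block model is

$$p^\circ_{\Lambda'}:=\min_\zeta P_{\Lambda'}(\zeta).$$

As a limit of pressures, $p^\circ_{\Lambda'}$ is convex in $\beta$ and in $h$.

**Removing the blocks.** Tile a large cube $\Lambda$ by translates of $\Lambda'$, leaving $o(n)$ sites over. Deleting all lattice couplings that are not inside a tile changes $U_\Lambda$ by at most $n\epsilon(\Lambda')+o(n)$, where

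$$\epsilon(\Lambda')=\frac1D\sum_{i\in\Lambda',\,j\notin\Lambda'}|K(i-j)|\longrightarrow0\quad\text{as $\Lambda'$ grows.}$$

Deleting the leftover spins from the SK term, and adjusting its normalization, changes its covariance by $o(n)$ uniformly. By Gaussian interpolation this changes the pressure by $o(1)$. Therefore

$$\limsup_\Lambda|p_\Lambda-p^\circ_{\Lambda'}|\le\epsilon(\Lambda').$$

Equation (1.1) is additive over non-interacting blocks and $1$-Lipschitz in its terminal condition. Hence also

$$\limsup_\Lambda\sup_\zeta|P_\Lambda(\zeta)-P_{\Lambda'}(\zeta)|\le\epsilon(\Lambda').$$

It follows that $P_\Lambda$ converges uniformly to a Lipschitz functional $P$, and that $p=\min P$. Lemma 7 passes to the limit, so $P$ is strictly convex. Its minimizer is therefore unique, and compactness gives

$$\zeta^\Lambda\to\zeta^*.\tag{3.2}$$

**Dependence on the parameters.** Differentiating (1.1) in $\theta=\beta^2$ gives

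$$\partial_\theta\Phi(0,0)=\frac12\int_0^1\mathbb E\big(\operatorname{tr}C_s+\zeta_s|u_s|^2\big)\,ds.$$

By (2.2), (2.7) and integration by parts,

$$\tfrac1n\mathbb E\operatorname{tr}C_s=1-\Gamma(1)+\int_s^1\zeta_t\Gamma'(t)\,dt=1-\zeta_s\Gamma(s)-\int_{(s,1]}\Gamma\,d\zeta.$$

Hence
$$\partial_\theta P_\Lambda(\zeta)=\frac12\Big(1-\int q\,\Gamma(q)\,d\zeta\Big)-\frac14\Big(1-\int q^2d\zeta\Big).$$

So $P$ is jointly Lipschitz in $(\zeta,\beta^2,h)$. Its unique minimizer is therefore continuous in $(\beta,h)$.

A convex function touched from above by a differentiable function is differentiable at the contact point, with the same derivative. Apply this to $p^\circ_\Lambda$ and use (2.9):

$$\partial_\beta p^\circ_\Lambda=\frac\beta2\Big(1-\int q^2d\zeta^\Lambda\Big),\qquad\partial_hp^\circ_\Lambda=\frac1n\sum_iu_{0,i}.\tag{3.3}$$

By (3.2) and bounded convergence, $p$ is $C^1$ in $\beta$, with derivative $\frac\beta2(1-\int q^2d\zeta^*)$. The functions $p_\Lambda$ are convex in $\beta$, so their derivatives $\frac\beta2(1-\mathbb E\langle R^2\rangle)$ converge to it. $\square$

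## 4. Proof of Theorem 2

For a function $V$ on $\{\pm1\}^\Lambda$, a superscript $V$ means that $U_\Lambda$ is replaced by $U_\Lambda+V$. The next lemma produces a measure that satisfies the stability condition and has relative entropy $o(n)$ with respect to the RFIM.

**Lemma 8.** Suppose $\zeta^*=\delta_q$. There are a field $Y$ of independent $N(0,\beta^2q)$ variables, a random probability measure $\nu$ on $\{\pm1\}^\Lambda$, and a random variable $\mathcal E\ge0$ with $\mathbb E\mathcal E=o(n)$, such that

$$\frac1n\mathbb E|\nu(\sigma)|^2\to q,\qquad\limsup_\Lambda\frac{\beta^2}n\mathbb E\|\operatorname{Cov}_\nu\|^2\le1,\tag{4.1}$$

and, simultaneously for all $V$,

$$\nu(V)\le f^V(Y)-f(Y)+\mathcal E\le\langle V\rangle^V_Y+\mathcal E.\tag{4.2}$$

*Proof.* Take $\zeta=\zeta^\Lambda$. By (3.2), there are $\epsilon_\Lambda\to0$ such that $\zeta([q-\epsilon_\Lambda,q+\epsilon_\Lambda])\to1$. Let $s$ be the largest support point in this interval. Then
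$$s\to q,\qquad \zeta_s\to1,\qquad \int_0^s\zeta_t\,dt\to0.$$

Put $\nu=\nu_s$ and $Y=\beta W_q$. Then (4.1) follows from (2.3), (2.7) and (2.9), because $0\preceq M\preceq M'$ implies $\|M\|\le\|M'\|$.

Jensen's inequality gives $f^V(x)-f(x)\ge\langle V\rangle_x$. Use the optimal control for $\Phi$ in the representation (2.6) of $\Phi^V$, and then apply (2.5):

$$\nu(V)\le\Phi^V(s,X_s)-\Phi(s,X_s)\le f^V(X_s)-f(X_s)+\frac{n\beta^2}2(1-\zeta_s).$$

This proves the first inequality in (4.2), with
$$\mathcal E=2\|X_s-Y\|_1+\frac{n\beta^2}2(1-\zeta_s).$$
By (2.10), $\mathbb E\mathcal E=o(n)$. The second inequality is convexity in $V$. $\square$

**Part (a).** Extend $Y$ to an i.i.d. field on $\mathbb Z^d$, with Gibbs state $\langle\cdot\rangle_\infty$. Let $\phi_i$ be either $\sigma_i$ or, for a fixed $z$, $\sigma_i\sigma_{i+z}$. Sums run over those $i$ for which $\phi_i$ is supported in $\Lambda$.

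Apply (4.2) to $V=\delta\sum_iy_i\phi_i$, where $\delta>0$ and $y_i$ is the sign of $\nu(\phi_i)-\langle\phi_i\rangle_\infty$. This gives

$$\sum_i|\nu(\phi_i)-\langle\phi_i\rangle_\infty|\le\sum_i|\langle\phi_i\rangle^V_Y-\langle\phi_i\rangle_\infty|+\mathcal E/\delta.$$

Condition $\langle\cdot\rangle_Y^V$ on the spins outside the cube of radius $\ell$ about $i$. For all but $o(n)$ sites $i$, the conditional law is within $L_\ell\delta+o(1)$, in total variation, of an RFIM measure in that cube with some boundary condition. Here $L_\ell$ depends only on $\ell$.

Uniqueness implies that, as $\ell\to\infty$, these RFIM expectations converge to $\langle\phi_i\rangle_\infty$ uniformly in the boundary condition. Indeed, every subsequential limit of the measures is a Gibbs state. Let $\Lambda$ grow, then $\delta\to0$, then $\ell\to\infty$. By stationarity and bounded convergence,

$$\frac1n\sum_i\mathbb E|\nu(\phi_i)-\langle\phi_i\rangle_\infty|\to0.$$

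Now (4.1) gives the equality in (AT), and the inequality in (AT) for every finite partial sum. This proves (AT).

Suppose now that $h=0$ and $q>0$. By uniqueness, $m(g)=\langle\sigma_0\rangle_\infty$ is odd in $g$, so it has mean zero. Changing a single field is a local tilt of the Gibbs state, so $\partial m/\partial g_z=\beta\sqrt q\,\langle\sigma_0;\sigma_z\rangle_\infty$. The Efron–Stein and Gaussian Poincaré inequalities give

$$q=\operatorname{Var}m\le\sum_z\mathbb E\operatorname{Var}_{g_z}m<\beta^2q\sum_z\mathbb E\langle\sigma_0;\sigma_z\rangle^2_\infty\le q.$$

The middle inequality is strict because the sums are finite and $m$ is not affine in $g_0$. This is a contradiction.

**Part (b).** Suppose $\zeta^*=\delta_q$. Put $u=\nu(\sigma)$, $I=\{i:|Y_i|\le1\}$ and $\gamma=1-\tanh(A+2)$. Apply (4.2) to $V=\sum_{i\in I}\operatorname{sgn}(u_i)\sigma_i$. By (2.10),

$$\sum_{i\in I}(1-u_i^2)\ge\sum_{i\in I}(1-|u_i|)\ge\gamma|I|-\mathcal E.$$

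Cauchy–Schwarz then gives

$$\frac1n\mathbb E\sum_i(1-u_i^2)^2\ge\gamma^2\,\mathbb P(|Y_0|\le1)-o(1).$$

The left side is the diagonal part of $\frac1n\mathbb E\|\operatorname{Cov}_\nu\|^2$. So (4.1) implies $\beta^2\gamma^2\,\mathbb P(\beta|g_0|\le1)\le1$, which fails for large $\beta$. $\square$

## 5. The critical line

From now on $K$ is the nearest-neighbour ferromagnetic interaction. We use the following known facts.

- **(I1)** For every $\Lambda$ and every external field, $0\le\langle\sigma_i;\sigma_j\rangle_x\le G(i-j)$. The lower bound is FKG. The upper bound is the inequality of Ding, Song and Sun [DSS, Corollary 1.3], combined with Griffiths' inequality.
- **(I2)** If $\kappa<\kappa_c$, then $G$ decays exponentially [ABF].
- **(I3)** $\mathrm{RFIM}_q$ almost surely has a unique Gibbs state if $d\le2$ and $q>0$ [AW]. The same holds for all $q$ if $\kappa\le\kappa_c$. In that case the boundary influence is largest in zero field [DSS, Theorem 1.1], where it vanishes (see [ADS] for $\kappa=\kappa_c$).
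- **(I4)** Every translation-invariant Gibbs state of the zero-field Ising model is a mixture of the plus and minus states [Bo, Ra]. Each therefore has two-point function $G$.

The use of (I1) along a Gaussian flow is in the spirit of [BD].

For $\zeta=\delta_q$ we have

$$D^2\Phi(s,x)=\mathbb E\,D^2f\big(x+\beta\sqrt{(q-s)_+}\,g\big).\tag{5.1}$$

So $0\le C_{s,ij}\le G(i-j)$. Moreover $C_{s,ii}^2\le1-u_{s,i}^2$ by (2.11). Hence (2.7) gives

$$\Gamma_{\delta_q}'(s)\le\beta^2\big(B-\Gamma_{\delta_q}(s)\big).\tag{5.2}$$

**Proof of Theorem 3.** (a) The map $q\mapsto\Gamma_{\delta_q}(q)=\frac1n\mathbb E|\nabla f(\beta\sqrt q\,g)|^2$ is continuous from $[0,1]$ to itself. Let $q$ be a fixed point, taking $q=0$ if $h=0$.

If $\beta^2B\le1$, then (5.2) shows that $H$ is convex. Also $H'(q)=0$. So $\zeta^\Lambda=\delta_q$, and by (3.2) the measure $\zeta^*$ is a point mass. It equals $\delta_0$ when $h=0$.

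(b) It remains to prove necessity. Suppose $h=0$ and $\zeta^*=\delta_0$. Then $Y=0$ in Lemma 8. Fix $z$, and let $\wp(\lambda)$ be the Ising pressure with the additional energy $\lambda\sum_i\sigma_i\sigma_{i+z}$. Taking $V=-\delta\sum_i\sigma_i\sigma_{i+z}$ in (4.2) gives

$$\liminf_\Lambda\frac1n\sum_i\mathbb E\nu(\sigma_i\sigma_{i+z})\ge\frac{\wp(0)-\wp(-\delta)}\delta.$$

One-sided derivatives of the pressure are expectations in translation-invariant Gibbs states [Ge, Chapter 16]. By (I4), the right side therefore tends to $G(z)$ as $\delta\downarrow0$.

By (4.1), $\frac1n\mathbb E|\nu(\sigma)|^2\to0$, so the same lower bound holds for the covariances. Apply Jensen's inequality and sum over finitely many $z$. The second part of (4.1) then gives $\beta^2B\le1$.

(c) Suppose $\zeta^*=\delta_q$. Theorem 2(a) and (I3) exclude $q>0$, and part (b) excludes $q=0$. $\square$

## 6. Proof of Theorem 4

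Fix $\kappa<\kappa_c$ and let $\chi=\sum_zG(z)<\infty$. By (I1), $0\preceq D^2f\preceq\chi I$.

For $\zeta=\delta_q$, symmetry and (5.1) give $|u_{0,i}|\le\chi|h|$. Integrating (5.2), we obtain

$$\Gamma_{\delta_q}(s)\le\chi^2h^2+B(1-e^{-\beta^2s}).\tag{6.1}$$

For general $\zeta$, let $T_s=D^3\Phi(s,X_s)$ and $Q_s=D^4\Phi(s,X_s)$. Define the following functions of $s$:

$$\mathsf a=\tfrac1n\mathbb E\|T\|^2,\qquad\mathsf b=\tfrac1n\mathbb E\operatorname{tr}C^3,\qquad\mathsf e=\tfrac1n\mathbb E\sum_{i,j,k,l}C_{il}T_{ijk}T_{ljk}.$$

By (2.11), $\mathsf b\ge\frac1n\sum_i\mathbb EC_{ii}^3\ge c$. Differentiating (1.1) three times shows that $T_{ijk}$ has drift
$$-\beta^2\zeta_s\sum_l\big(C_{il}T_{ljk}+C_{jl}T_{ilk}+C_{kl}T_{ijl}\big).$$
Together with (2.1), Itô's formula gives, for almost every $s$,

$$\Gamma''=\beta^4(\mathsf a-2\zeta_s\mathsf b),\tag{6.2}$$

$$\mathsf a'=\beta^2\Big(\tfrac1n\mathbb E\|Q\|^2-6\zeta_s\mathsf e\Big),\qquad\mathsf b'=3\beta^2\Big(\mathsf e-\tfrac{\zeta_s}n\mathbb E\operatorname{tr}C^4\Big).\tag{6.3}$$

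For fixed $\Lambda$, the functions $\Gamma'$, $\mathsf a$ and $\mathsf b$ are Lipschitz.

### 6.1 Full replica symmetry breaking

Let $h=0$, $\zeta=\zeta^\Lambda$ and $q_\Lambda=\max\operatorname{supp}\zeta$. We exclude gaps by studying the sign of $\Gamma''$, as [Zh, L2] do for the SK model. The ratio $\mathsf a/(2\mathsf b)$ appears for that model in [AC2]. In place of their one-dimensional estimates, we use a Poincaré inequality.

**Step 1: $\limsup_\Lambda q_\Lambda\to0$ as $\beta\downarrow\beta_c$.** Put $\eta=\int_0^1(1-\zeta_s)\,ds$. By (3.2) and Theorems 1 and 3, $\lim_\Lambda\eta\to0$ as $\beta\downarrow\beta_c$.

Convexity of $\Phi$ and (2.5) give, for all $x,y$,

$$y\cdot\nabla\Phi(s,x)\le\Phi(s,x+y)-\Phi(s,x)\le y\cdot\nabla f(x)+\frac\chi2|y|^2+\frac{n\beta^2\eta}2.$$

Optimizing in $y$ yields $|\nabla\Phi-\nabla f|^2\le\chi\beta^2\eta n$.

Drive the diffusions for $\zeta$ and $\delta_0$ by the same Brownian motion. Since $\nabla f$ is $\chi$-Lipschitz, Gronwall's inequality keeps them within distance $L\sqrt{\eta n}$. Hence $\sup_s|\Gamma_\zeta-\Gamma_{\delta_0}|\le L\sqrt\eta$. By (2.9) and (6.1),

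$$q_\Lambda\le B(1-e^{-\beta^2q_\Lambda})+L\sqrt\eta.$$

The claim follows, because $B(1-e^{-q/B})<q$ for all $q>0$.

From now on, take $\beta>\beta_c$ close enough to $\beta_c$, and $\Lambda$ large enough, that

$$\beta^2\chi\,q_\Lambda\le1/144.\tag{6.4}$$

**Step 2: a Poincaré inequality.** Let $M(s)=\sup_x\|D^2\Phi(s,x)\|_{\rm op}$, a continuous function. By (2.5), $\Phi(q_\Lambda,\cdot)-f$ is constant. Applying (2.2) from arbitrary starting points gives

$$M(s)\le\chi+\beta^2\int_s^{q_\Lambda}M(t)^2\,dt\qquad(s\le q_\Lambda).$$

By (6.4), it follows that $M\le2\chi$ on $[0,q_\Lambda]$.

The drift of $X$ is therefore $2\beta^2\chi$-Lipschitz on this interval. So the Malliavin derivative of $X_s$ has operator norm at most $\beta e^{2\beta^2\chi s}\le\sqrt2\,\beta$. For smooth $\varphi$ with bounded gradient, the Clark–Ocone formula gives

$$\operatorname{Var}\varphi(X_s)\le2\beta^2s\,\mathbb E|\nabla\varphi(X_s)|^2\qquad(s\le q_\Lambda).\tag{6.5}$$

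**Step 3: for $s_0>0$, $\mathsf a\ge c(s_0)>0$ on $[s_0,q_\Lambda]$.** By (2.11), $C_{s,ii}\ge c_1>0$ on the event $\{|W_{s,i}|\le1\}$. By (2.10),
$$u_{s,i}\ge\mathbb E_s\tanh(\beta W_{1,i}-\beta^2-A).$$
Hence $C_{s,ii}\le1-u_{s,i}^2\le c_1/2$ on $\{W_{s,i}\ge L\}$, for a suitable $L$.

Both events have probability bounded below for $s\in[s_0,1]$. Thus $\operatorname{Var}C_{s,ii}\ge c(s_0)$. Apply (6.5) to $\partial_i^2\Phi(s,\cdot)$ and sum over $i$ to obtain the claim.

**Step 4: a single crossing.** Let $\rho=\mathsf a/(2\mathsf b)$. Since $\mathsf b\le(2\chi)^3$, Step 3 gives $\rho\ge c(s_0)$ on $[s_0,q_\Lambda]$.

The function $\Phi(s,\cdot)$ is even and the law of $X_s$ is symmetric. So $\mathbb ET_s=0$. Applying (6.5) to every entry of $T_s$ gives
$$\mathsf a\le\frac{2\beta^2s}n\,\mathbb E\|Q\|^2.$$
Also $0\le\mathsf e\le2\chi\mathsf a$. Substituting into (6.3), we get

$$\frac{\rho'}\rho\ge\frac1{2s}-12\beta^2\chi(1+\rho).$$

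By (6.4),

$$\rho'\ge\frac\rho{4s}>0\quad\text{almost everywhere on }\{s\in(0,q_\Lambda):\rho(s)<2\}.\tag{6.6}$$

Consequently, for each $m\in[0,1]$, the function $\rho-m$ has at most one zero in $(0,q_\Lambda)$. It can change sign only from negative to positive.

**Step 5: there are no gaps.** By (6.2), $\Gamma''=2\beta^4\mathsf b\,(\rho-\zeta_s)$.

Suppose $s_1<s_2$ are support points with no mass between them. Then $\zeta_s$ is constant on $(s_1,s_2)$. By Step 4, $\Gamma'$ is strictly decreasing and then strictly increasing there, where either part may be empty. By (2.9), $\Gamma'\le1$ at both endpoints, so $\Gamma'<1$ inside. This contradicts $\Gamma(s_2)-\Gamma(s_1)=s_2-s_1$.

Suppose next that $s_2=\min\operatorname{supp}\zeta>0$. Then $\Gamma''>0$ on $(0,s_2)$, so again $\Gamma'<1$ there. This contradicts $\Gamma(0)=0$ and $\Gamma(s_2)=s_2$.

Thus $\operatorname{supp}\zeta^\Lambda=[0,q_\Lambda]$. On this interval $\Gamma(s)=s$. By (6.2) and right-continuity, $\zeta_s=\rho(s)$ for $s<q_\Lambda$. In particular $\rho\le1$, and (6.6) gives

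$$\zeta^\Lambda([s,t])\ge c(s_0)(t-s)\qquad(s_0\le s<t<q_\Lambda).$$

Pass to a subsequence along which $q_\Lambda\to q_*$. By (3.2), $\zeta^*$ is carried by $[0,q_*]$ and satisfies the same lower bound. Finally, $q_*>0$ by Theorem 3(b). This proves (a).

### 6.2 Exactness of the de Almeida–Thouless condition

Necessity follows from Theorem 2(a) and (I3). For sufficiency we first prove

$$\|D^3f(x)\|^2\le L\sum_l|x_l+h|.\tag{6.7}$$

For $S\subset\Lambda$, write $\sigma_S=\prod_{i\in S}\sigma_i$. The functions $\sum_{i\in S}\sigma_i\pm\sigma_S$ are increasing. So FKG and (I1) give

$$|\langle\sigma_S;\sigma_l\rangle_x|\le\sum_{i\in S}G(i-l).\tag{6.8}$$

We have
$$\partial_{ijk}f=\langle\sigma_i\sigma_j;\sigma_k\rangle-\langle\sigma_i\rangle\langle\sigma_j;\sigma_k\rangle-\langle\sigma_j\rangle\langle\sigma_i;\sigma_k\rangle.$$
Thus $|\partial_{ijk}f|\le2G(i-k)+2G(j-k)$. Relabel the points so that $k$ is at distance at least $\frac12\operatorname{diam}\{i,j,k\}$ from both other points. By (I2),
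$$|\partial_{ijk}f|\le Le^{-c\operatorname{diam}\{i,j,k\}}.$$

On the other hand, $\partial_{ijk}f$ vanishes when all the total fields $x_l+h$ vanish. It is a polynomial in the moments $\langle\sigma_S\rangle_x$ with $S\subset\{i,j,k\}$. So (6.8) gives

$$|\partial_{ijk}f(x)|\le L\sum_l\big(G(i-l)+G(j-l)+G(k-l)\big)|x_l+h|.$$

Multiplying the last two bounds and summing over $i,j,k$ proves (6.7).

Now take $\zeta=\delta_q$. For $s\ge q$ we have $T_s=D^3f(X_s)$, so $\mathsf a(s)\le L(|h|+\sqrt s)$. Since $\mathsf b\ge c$, we can choose $s_0>0$ and then $\varepsilon>0$, independently of $q$ and $\Lambda$, with two properties. Whenever $|\beta-\beta_c|<\varepsilon$ and $|h|<\varepsilon$:

- $\mathsf a(s)\le2\mathsf b(s)$ for $q\le s\le s_0$;
- the right side of (6.1) is strictly less than $s$ for all $s\in[s_0,1]$.

Suppose $q$ satisfies (AT). By uniqueness (I3) and the domination (I1),
$$\Gamma(q)\to q,\qquad\limsup_\Lambda\Gamma'(q)\le1.$$
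The second property above forces $q<s_0$. By (6.2), $\Gamma'$ is nondecreasing on $[0,q]$ and nonincreasing on $[q,s_0]$. So $\Gamma'\le1+o(1)$ on $[0,s_0]$.

It follows that $\Gamma(s)-s\ge-o(1)$ on $[0,q]$ and $\Gamma(s)-s\le o(1)$ on $[q,1]$, uniformly in $s$. Thus $H\ge H(q)-o(1)$. By (2.8), $\delta_q$ minimizes $P$. This proves (b). $\square$

## 7. Proof of Theorem 5

Let $b^\Lambda_i=\sum_{j\notin\Lambda}K(i-j)$ be the field induced by plus boundary conditions. Write $\mathbf 1$ for the all-ones vector.

### 7.1 Dimensions one and two

Suppose $m_*>0$. We show that the Parisi measure then generates a quenched Gaussian field. The argument of Aizenman and Wehr [AW], in a form close to [AP], then gives a contradiction.

**Step 1: the effective random field.** For $h>0$, convexity gives $\liminf_\Lambda\partial_hp^\circ_\Lambda\ge m_*$. By (2.9) and (3.3), every $q\in\operatorname{supp}\zeta^\Lambda$ satisfies

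$$q=\Gamma(q)\ge\Gamma(0)\ge(\partial_hp_\Lambda^\circ)^2.$$

Let $\Lambda$ grow, and then let $h\downarrow0$. We find that the zero-field minimizer, which we now call $\zeta$, is carried by $[a,1]$ with $a=m_*^2$.

Let $F_\Lambda=\Phi_{\Lambda,\zeta}(a,\cdot)$, computed at $h=0$. Let $Y$ be an i.i.d. $N(0,\beta^2a)$ field on $\mathbb Z^d$. At field $h$ we have $\Phi_{\Lambda,\zeta}(0,0)=\mathbb EF_\Lambda(Y+h\mathbf 1)$. Moreover, for $h>0$,
$$P(\zeta;h)-P(\zeta;0)\ge p(h)-p(0)\ge m_*h.$$
Convexity therefore gives

$$\liminf_\Lambda\frac1n\sum_i\mathbb E\,\partial_iF_\Lambda(Y+h\mathbf 1)\ge m_*\qquad(h>0).\tag{7.1}$$

**Step 2: monotonicity.** All second derivatives $\partial_{ij}F_\Lambda$ are nonnegative. This holds for $f_\Lambda$ by FKG. Each step of the recursion in Section 2.1 preserves it, because the heat kernel is log-supermodular and marginals of log-supermodular functions are log-supermodular [KR]. General $\zeta$ follows by continuity.

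We claim that, for cubes $\Lambda'\subset\Lambda$ and $i\in\Lambda'$,

$$\partial_iF_\Lambda(x)\le\partial_iF_\Lambda(x+b^\Lambda)\le\partial_iF_{\Lambda'}(x+b^{\Lambda'}).\tag{7.2}$$

The first inequality is immediate. For the second, add $t>0$ to all coordinates in $\Lambda\setminus\Lambda'$, which increases the middle term. We have

$$f_\Lambda(x+b^\Lambda+t\mathbf 1_{\Lambda\setminus\Lambda'})=f_{\Lambda'}(x+b^{\Lambda'})+\sum_{j\in\Lambda\setminus\Lambda'}(x_j+t)+\text{const}+O\Big(e^{-2t}\sum_je^{-2x_j}\Big).$$

By (2.6), the corresponding solutions of (1.1), after subtracting $t|\Lambda\setminus\Lambda'|$, converge pointwise as $t\to\infty$. By convexity their gradients converge too. This proves (7.2).

Define
$$M_i(Y)=\inf_{\Lambda'\ni i}\partial_iF_{\Lambda'}(Y+b^{\Lambda'}).$$
This is a stationary ergodic field. For a fixed cube $\Lambda'\ni0$, apply (7.2) to its translates in (7.1) and let $h\downarrow0$. We get $\mathbb E\,\partial_0F_{\Lambda'}(Y+b^{\Lambda'})\ge m_*$. Monotone convergence then gives $\mathbb EM_0\ge m_*$.

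**Step 3: the contradiction.** Put

$$\Psi(x)=F_\Lambda(x+b^\Lambda)-F_\Lambda(x-b^\Lambda),\qquad S(x)=\frac1n\sum_i\partial_i\Psi(x)\ge0.$$

Since $d\le2$, we have $|\Psi|\le2\|b^\Lambda\|_1\le8\kappa\sqrt n$. Since $F_\Lambda$ is even,
$$S(Y)\ge\frac1n\sum_i\big(M_i(Y)+M_i(-Y)\big).$$
By the ergodic theorem, $\mathbb P(S(Y)\ge m_*)\to1$.

Fix $\tau$. On $\Lambda$, the density of $Y+\tau n^{-1/2}\mathbf 1$ with respect to the law of $Y$ has second moment $e^{\tau^2/(\beta^2a)}$. By Cauchy–Schwarz, it follows that $\mathbb P(S(Y+\tau n^{-1/2}\mathbf 1)\ge m_*)\to1$ as well. Hence, for every $t>0$,

$$16\kappa\ge\frac{\mathbb E\big[\Psi(Y+tn^{-1/2}\mathbf 1)-\Psi(Y)\big]}{\sqrt n}=\int_0^t\mathbb ES(Y+\tau n^{-1/2}\mathbf 1)\,d\tau\ge tm_*-o(1).$$

This is impossible for large $t$, which proves (a).

### 7.2 Dimensions three and higher

Let $\langle\cdot\rangle^+$ be the $\mathrm{RFIM}_q$ measure in $\Lambda$ with plus boundary conditions. Let $\mathcal C_i$ be the cluster of minus spins containing $i$, which is empty if $\sigma_i=1$.

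**Step 1: minus clusters are small.** We show that

$$\sup_{\Lambda,\ i\in\Lambda,\ q\in[0,1],\ h\ge0}\mathbb E\langle|\mathcal C_i|\rangle^+\le\omega(\kappa),\qquad\text{where }\omega(\kappa)\to0\text{ as }\kappa\to\infty.\tag{7.3}$$

By FKG we may take $h=0$. We follow the Peierls argument of Ding and Zhuang [DZ], keeping track of tails.

Let $\mathfrak A_\ell$ be the family of connected sets $S\subset\Lambda$ that contain $i$, have connected complement in $\mathbb Z^d$, and have $\ell$ boundary edges. Then $|\mathfrak A_\ell|\le L^\ell$, and $|S|\le\ell^{d/(d-1)}$ for $S\in\mathfrak A_\ell$. In this step, constants depend only on $d$.

Let $Z(g)$ be the RFIM partition function, and let $g^S$ be $g$ with its signs reversed on $S$. Put $D_S=\log Z(g^S)-\log Z(g)$. By [DZ, Lemma 3.1],

$$\mathbb P(|D_S-D_{S'}|\ge t)\le2\exp\Big(-\frac{t^2}{8\beta^2|S\triangle S'|}\Big).$$

For $d\ge3$, the estimate of Fisher, Fröhlich and Spencer [FFS] (see [DZ, Section 3.2]) gives
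$$\mathbb E\max_{S\in\mathfrak A_\ell}\Big|\sum_{j\in S}g_j\Big|\le L\ell.$$

Apply the generic chaining tail bound and the majorizing measure theorem [Ve, Theorems 8.5.5 and 8.6.1] on $\mathfrak A_\ell\cup\{\emptyset\}$. They bound a process with these increments in terms of the Gaussian width and the diameter of the index set:

$$\mathbb P\Big(\max_{S\in\mathfrak A_\ell}D_S>L\beta\big(\ell+t\,\ell^{d/(2d-2)}\big)\Big)\le2e^{-t^2}.$$

Since $(d-2)/(d-1)\ge1/2$, for $\kappa\ge2L\beta$ we obtain
$$\mathbb P\Big(\max_{S\in\mathfrak A_\ell}D_S>\kappa\ell\Big)\le2e^{-c\kappa^2\beta^{-2}\sqrt\ell}.$$

If filling the holes of $\mathcal C_i$ produces $S\in\mathfrak A_\ell$, then every boundary edge of $S$ joins opposite spins. Reversing both $\sigma$ and $g$ on $S$ shows that this event has Gibbs probability at most $e^{-2\kappa\ell+D_S}$. So (7.3) holds with

$$\omega(\kappa)=\sum_{\ell\ge1}\ell^{3/2}\Big(L^\ell e^{-\kappa\ell}+2e^{-c\kappa^2\beta^{-2}\sqrt\ell}\Big).$$

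**Step 2: the susceptibility is small.** Condition on a nonempty value of $\mathcal C_i$ that does not contain $j$. Its outer boundary consists of plus spins. By the Markov property and FKG, the conditional probability that $\sigma_j=-1$ is at most the unconditional one. Hence

$$\langle\sigma_i;\sigma_j\rangle^+\le4\langle\mathbf 1_{\{j\in\mathcal C_i\}}\rangle^+,\qquad\text{so}\qquad\sum_j\mathbb E\langle\sigma_i;\sigma_j\rangle^+\le4\omega(\kappa).$$

**Step 3: conclusion.** Let $h\ge0$, and define $P^+_\Lambda$ using the energy $U_\Lambda(\sigma)+b^\Lambda\cdot\sigma$. Since $\|b^\Lambda\|_1=o(n)$, $P_\Lambda^+$ also converges uniformly to $P$. Section 2.1 applies to it.

Choose $q$ with $\Gamma_{\delta_q}(q)=q$, as in Section 5. By (5.1) and FKG, $0\le C_{s,ij}\le1$. So (2.1) shows that $\mathbb EC_{s,ij}$ is nonincreasing in $s$. Its initial value is $\mathbb E\langle\sigma_i;\sigma_j\rangle^+$. Therefore

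$$\Gamma'(s)\le\frac{\beta^2}n\sum_{i,j}\mathbb EC_{s,ij}\le4\beta^2\omega(\kappa).$$

Take $\kappa$ so large that $4\beta^2\omega\le1$ and $\omega\le1/4$. Then $H$ is convex with $H'(q)=0$, so $\delta_q$ minimizes $P_\Lambda^+$. Passing to the limit proves (RS) for $h\ge0$, and symmetry gives it for $h\le0$.

Finally, (7.3) gives $\mathbb E\langle\sigma_i\rangle^+\ge1-2\omega\ge1/2$. Hence, for every $q$ and every $h\ge0$,

$$P(\delta_q;h)\ge P(\delta_q;0)+h/2.$$

Minimizing over $q$ gives $p(h)\ge p(0)+h/2$, so $m_*\ge1/2$. $\square$

## References

[ABF] M. Aizenman, D. Barsky, R. Fernández, The phase transition in a general class of Ising-type models is sharp, *J. Stat. Phys.* 47 (1987).

[AC1] A. Auffinger, W.-K. Chen, The Parisi formula has a unique minimizer, *Comm. Math. Phys.* 335 (2015).

[AC2] A. Auffinger, W.-K. Chen, On properties of Parisi measures, *Probab. Theory Related Fields* 161 (2015).

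[ADS] M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, *Comm. Math. Phys.* 334 (2015).

[AP] M. Aizenman, R. Peled, A power-law upper bound on the correlations in the 2D random field Ising model, *Comm. Math. Phys.* 372 (2019).

[AW] M. Aizenman, J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, *Comm. Math. Phys.* 130 (1990).

[BD] R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for near critical Ising models, *Comm. Pure Appl. Math.* 77 (2024).

[Bo] T. Bodineau, Translation invariant Gibbs states for the Ising model, *Probab. Theory Related Fields* 135 (2006).

[CGL] F. Comets, G. Giacomin, J. L. Lebowitz, The Sherrington–Kirkpatrick model with short range ferromagnetic interactions, *C. R. Acad. Sci. Paris Sér. I* 328 (1999).

[CGT] F. Comets, F. Guerra, F. L. Toninelli, The Ising–Sherrington–Kirkpatrick model in a magnetic field at high temperature, *J. Stat. Phys.* 120 (2005).

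[Cha] S. Chatterjee, Absence of replica symmetry breaking in the random field Ising model, arXiv:1404.7178.

[Che] W.-K. Chen, On the mixed even-spin Sherrington–Kirkpatrick model with ferromagnetic interaction, *Ann. Inst. H. Poincaré Probab. Stat.* 50 (2014).

[CM] H.-B. Chen, J.-C. Mourrat, On the free energy of vector spin glasses with non-convex interactions, *Probab. Math. Phys.* 6 (2025); arXiv:2311.08980.

[DP] H. Duminil-Copin, R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, arXiv:2404.05700.

[DSS] J. Ding, J. Song, R. Sun, A new correlation inequality for Ising models with external fields, *Probab. Theory Related Fields* 186 (2023); arXiv:2107.09243.

[DZ] J. Ding, Z. Zhuang, Long range order for random field Ising and Potts models, *Comm. Pure Appl. Math.* 77 (2024); arXiv:2110.04531.

[FFS] D. Fisher, J. Fröhlich, T. Spencer, The Ising model in a random magnetic field, *J. Stat. Phys.* 34 (1984).

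[Ge] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed., de Gruyter, 2011.

[Gu] F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, *Comm. Math. Phys.* 233 (2003).

[JT] A. Jagannath, I. Tobasco, Some properties of the phase diagram for mixed $p$-spin glasses, *Probab. Theory Related Fields* 167 (2017).

[KR] S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities I, *J. Multivariate Anal.* 10 (1980).

[L1] P. Lopatto, Replica symmetry up to the de Almeida–Thouless line in the Sherrington–Kirkpatrick model, arXiv:2604.11921.

[L2] P. Lopatto, Full replica symmetry breaking in the Sherrington–Kirkpatrick model, arXiv:2607.11756.

[Pa] D. Panchenko, Free energy in the mixed $p$-spin models with vector spins, *Ann. Probab.* 46 (2018).

[Ra] A. Raoufi, Translation-invariant Gibbs states of the Ising model: general setting, *Ann. Probab.* 48 (2020); arXiv:1710.07608.

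[Ta] M. Talagrand, The Parisi formula, *Ann. of Math.* 163 (2006).

[To] F. L. Toninelli, About the Almeida–Thouless transition line in the Sherrington–Kirkpatrick mean-field spin glass model, *Europhys. Lett.* 60 (2002).

[Ve] R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018.

[Zh] Y. Zhou, Existence of full replica symmetry breaking for the Sherrington–Kirkpatrick model at low temperature, arXiv:2504.00269.
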